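\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb, fullpage}

\newtheorem{theorem}{Theorem}[subsection]
\numberwithin{equation}{theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}

\def\FF{\mathbb{F}} \def\PP{\mathbb{P}} \def\QQ{\mathbb{Q}} \def\ZZ{\mathbb{Z}}
\def\cA{\mathcal{A}} \def\cC{\mathcal{C}} \def\cE{\mathcal{E}} \def\cF{\mathcal{F}}
\def\cI{\mathcal{I}} \def\cJ{\mathcal{J}} \def\cM{\mathcal{M}} \def\cO{\mathcal{O}}
\def\cV{\mathcal{V}} \def\alg{\mathrm{alg}} \def\perf{\mathrm{perf}}
\DeclareMathOperator{\Frac}{Frac} \DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL} \DeclareMathOperator{\Hom}{Hom}
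\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Semistable reduction for overconvergent $F$-isocrystals\\ in degree bounded by the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given an overconvergent $F$-isocrystal on a variety of characteristic $p$,
Kedlaya's semistable reduction theorem provides a finite extension of the
function field over which all local monodromy becomes unipotent. We show that
the degree of this extension can be bounded in terms of $p$ and the rank $r$
over $\QQ_p$ alone. The bound is independent of the variety, its dimension, the
perfect base field, and the ramification, and it also holds for partially
overconvergent $F$-isocrystals. For overconvergent $F$-isocrystals over a finite
field, we show that the optimal bound for the prime-to-$p$ part of the degree is
$\prod_{i=1}^r (p^i-1)$. The main step extends level structures from Newton
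strata to the function field, by approximating them at all ramified valuations
at once.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper gives a uniform version of the semistable reduction theorem for
overconvergent $F$-isocrystals. That theorem was conjectured by Shiho and proved
by Kedlaya in a series of papers ending with \cite{K4}. It states that after an
alteration, such an isocrystal acquires a logarithmic extension with nilpotent
residues. A second proof, allowing nondiscrete coefficient fields, appears in
\cite{Kfam}. There are also versions over Laurent series fields, due to Liu
\cite{Liu}, and for modules defined only near the boundary, due to Du \cite{Du}.
Kedlaya's alteration is assembled from local ones using the compactness of a
space of valuations, and this leaves its degree uncontrolled.

For a lisse $\QQ_\ell$-sheaf of rank $r$ with quasi-unipotent local monodromy,
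one need only trivialize a lattice modulo $\ell^2$. The degree then divides
$\#\GL_r(\ZZ/\ell^2)$, whatever the variety. The same recipe works for unit-root
$F$-isocrystals, by Tsuzuki \cite{Tsu}. A general $F$-isocrystal has no residual
representation. Over a finite field one can borrow that of an \'etale companion
\cite{AE, Kcomp}, but its size depends on the field of Frobenius traces. The
closest result on degrees that we know is due to Esnault and Srinivas \cite{ES}.
They make a $\overline{\QQ}_\ell$-local system tame outside codimension $2$,
using a cover whose degree is bounded in terms of the variety, the rank, and a
divisor bounding the ramification.

\subsection{Uniform bounds}

Our main result, Theorem~\ref{T:main}, is that $F$-isocrystals obey a bound of
the same kind as $\QQ_\ell$-sheaves. If the rank over $\QQ_p$ is $r$, there is a
separable extension of the function field of degree at most $p^{c(r)}$, with
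$c(r)$ explicit, such that the isocrystal is semistable on \emph{every} normal
crossings alteration whose function field contains it. Nothing else enters the
bound, not even the dimension. Over a finite field, and with full
overconvergence, Theorem~\ref{T:sharp} shows that the prime-to-$p$ part of the
degree can be made to divide $\#\GL_r(\FF_p)$, and that this is optimal.

Three limitations should be noted. We use the theorem of \cite{K4} as an input
and do not reprove it. Passing from the field extension to a smooth variety
requires desingularization; in dimension at least $4$ we do this by a theorem of
Temkin, which adds an uncontrolled power of $p$ to the degree. Finally, our
$c(r)$ is very large, and we do not know whether the optimal bound of
Theorem~\ref{T:sharp} holds over every perfect field.

\subsection{Level structures along Newton strata}

Pass to a Galois alteration on which the isocrystal is semistable. Its local
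monodromy is then the action of inertia groups on the fibres of the logarithmic
extension. Along a Newton stratum, a slope divisible lattice yields a finite
\'etale local system which detects this action. The Drinfeld--Kedlaya theorem on
gaps between slopes \cite{DK} bounds the number of strata in terms of $r$.

These local systems live only on the strata, which need not be affine, and in
general they do not extend to Zariski neighborhoods. However, it is enough to
approximate them at those valuations where monodromy remains to be killed. This
set of valuations turns out to admit approximate partitions of unity by rational
functions. We construct these from an ample hypersurface all of whose points
split in a given cover. The use of anisotropic forms for such a purpose is
familiar from the theory of holomorphy rings; see \cite{ADF}.

\subsection{Structure of the paper}

In Section~\ref{sec:prelim}, we state the results and translate semistability
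into a condition on inertia groups. In Section~\ref{sec:approx}, we prove the
approximation theorem, which does not involve isocrystals. In
Section~\ref{sec:lattices}, we construct the strata and the level structures.
In Section~\ref{sec:induct}, we prove the main theorem by induction on the
strata. In Section~\ref{sec:sharp}, we discuss optimality.

\begin{notation}
Throughout, $k$ is a perfect field of characteristic $p>0$. Let $K$ be a complete
discretely valued field of characteristic $0$, with residue field $k$ and
absolute ramification index $e$, carrying a continuous lift of the $q$-power
Frobenius. A \emph{smooth pair} is a smooth variety together with a strict normal
crossings divisor. We write $\sigma$ for the Witt vector Frobenius. For a
positive integer $r$, put
\[
h = r!, \qquad m = (2h^3r^6)^r, \qquad H_r = \GL_r(W_2(\FF_{p^h})), \qquad
\Pi_r = \prod_{i=1}^r (p^i-1).
\]
\end{notation}

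\section{Preliminaries}
\label{sec:prelim}

In this section, we state our theorems. We then reduce the main one to a
statement about finite groups acting on perfect schemes.

\subsection{Semistable reduction with bounds}

\begin{hypothesis} \label{H:main}
Let $X$ be an irreducible $k$-variety of positive dimension, and put $F = k(X)$.
Let $Z \subsetneq X$ be a closed subset with $X \setminus Z$ smooth. Let $\cE$ be
an $F$-isocrystal of rank $n$ over $K$ on $X \setminus Z$, overconvergent along
$Z$. Put $r = ne \log_p q$.
\end{hypothesis}

\begin{defn}
We say that $\cE$ is \emph{semistable on} an alteration $f: X_1 \to X$ if
$(X_1, f^{-1}(Z))$ is a smooth pair, and $f^*\cE$ extends to a convergent
log-$F$-isocrystal with nilpotent residues on that pair. Kedlaya's theorem
\cite[Theorem~2.4.4]{K4} is that $\cE$ is semistable on some separable alteration.
\end{defn}

\begin{theorem}[Uniform semistable reduction] \label{T:main}
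There is a tower of fields $F = F_0 \subseteq \cdots \subseteq F_m = F'$, in
which each step is Galois with group a subgroup of $H_r$, having the following
property. If $f: X_1 \to X$ is an alteration with $F' \subseteq k(X_1)$ and
$(X_1, f^{-1}(Z))$ a smooth pair, then $\cE$ is semistable on $X_1$. In particular,
\[
[F':F] \ \text{ divides } \ (\#H_r)^m \leq p^{2hr^2m}.
\]
\end{theorem}

The proof is completed in \S\ref{subsec:completion}.

\begin{cor} \label{C:main}
The isocrystal $\cE$ is semistable on a separable alteration whose degree divides
$p^a (\#H_r)^m$ for some $a \geq 0$. One can take $a = 0$ if $\dim X \leq 3$, and
more generally in any dimension in which pairs admit log resolutions.
\end{cor}
\begin{proof}
By \cite[Theorem~1.2.5]{Tem}, a $k$-variety with a nowhere dense closed subset
becomes a smooth pair after a separable alteration of $p$-power degree. In
dimension at most $3$, a modification suffices \cite{CP}. Apply this to the
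normalization of $X$ in $F'$.
\end{proof}

\begin{theorem} \label{T:sharp}
Suppose that $k$ is finite and $X$ is proper. Then $\cE$ is semistable on a
separable alteration of degree $p^a \Pi_r$ for some $a \geq 0$. For every $r$,
this becomes false if $\Pi_r$ is replaced by a positive integer which it does not
divide.
\end{theorem}

This is proved in Section~\ref{sec:sharp}.

\begin{lemma} \label{L:reduce}
In proving the existence assertions above, we may assume that $K = W(k)[1/p]$,
that $q=p$, and that the generic slopes of $\cE$ lie in $[0,r]$.
\end{lemma}
\begin{proof}
Restrict scalars to $W(k)[1/p]$, and take the sum of the pullbacks by the
$p^i$-power Frobenius for $0 \leq i < \log_p q$. The result has rank $r$ and a
$p$-power Frobenius structure. Its scalar extension to $K$ has $\cE$ as a summand,
so its unipotence along a divisor implies that of $\cE$. Such unipotence is
equivalent to logarithmic extendability, as recalled in the proof of
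Lemma~\ref{L:test} below.

Restriction to convergent $F$-isocrystals on $X \setminus Z$ is fully faithful
\cite[Theorem~4.2.1]{K2}, so it preserves indecomposability. Consecutive generic
slopes of an indecomposable convergent $F$-isocrystal on a smooth irreducible
variety differ by at most $1$ \cite[Theorem~1.1.5]{DK}. It therefore suffices to
multiply the Frobenius of each indecomposable summand by a suitable integral
power of $p$.
\end{proof}

We make these assumptions from now on.

\subsection{Testing on curves}

\begin{defn}
A \emph{test curve} consists of an algebraically closed field
$\kappa \supseteq k$, a smooth connected curve $C$ over $\kappa$, a closed point
$c \in C$, and a $k$-morphism $C \to X$ taking the generic point to the generic
point. The $p$-adic local monodromy theorem attaches to $\cE|_C$ a
representation of the inertia group at $c$ with finite image, together with a
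commuting nilpotent operator \cite[Theorem~4.45]{Kover}. This \emph{local
monodromy representation} is compatible with finite covers of $C$. It is trivial
exactly when $\cE|_C$ is unipotent at $c$.

An algebraic extension $F'$ of $F$ is \emph{stabilizing} if this representation
is trivial for every test curve for which $F \to \kappa(C)$ extends to $F'$. This
property is unaffected by purely inseparable extensions of $F'$, and by
modifications of $X$.
\end{defn}

\begin{lemma} \label{L:test}
Let $f: X_1 \to X$ be an alteration, and let $(X_1, D)$ be a smooth pair with
$D \supseteq f^{-1}(Z)$. Then $f^*\cE$ extends to a convergent log-$F$-isocrystal
with nilpotent residues on $(X_1,D)$ if and only if $k(X_1)$ is stabilizing.
\end{lemma}
\begin{proof}
An extension can be pulled back to test curves, which gives one direction. For
the other, recall from \cite[Theorem~6.4.5]{K1} that restriction is an equivalence
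from convergent log-isocrystals with nilpotent residues on $(X_1,D)$ to
isocrystals overconvergent along $D$ with unipotent monodromy. In particular,
Frobenius structures extend. Unipotence along a component of $D$ may be checked
on the generic annulus, after any complete extension of its field of constants
\cite[Proposition~3.4.3]{K1}. Choose \'etale coordinates $t_1,\dots,t_d$ in which
the component is $t_1=0$. The geometric generic fibre of $(t_2,\dots,t_d)$ then
supplies a test curve which computes this annulus.
\end{proof}

\subsection{Inertia groups and fibres}

\begin{defn}
For $G$ a finite group, a \emph{$G$-variety} is the perfection $Y$ of a normal
integral quasi-projective $k$-scheme with a faithful $k$-linear action of $G$.
A \emph{modification} of $Y$ is a $G$-variety, perfectly projective and
birational over $Y$. Any finite collection of blowups of open subsets of $Y$ is
dominated by one. Subschemes of perfect schemes always carry their reduced
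structure.

Write $Y^g$ for the fixed subscheme of $g \in G$, and $G_y$ for the stabilizer of
a geometric point $y$. For a Krull valuation $w$, with valuation ring $\cO_w$ and
residue field $\kappa_w$, the \emph{inertia group} $I_w$ consists of the
automorphisms which preserve $\cO_w$ and act trivially on $\kappa_w$.
\end{defn}

\begin{defn}
An \emph{isocrystal} $\cM$ on a perfect scheme is a compatible system of finite
projective $W(S)[1/p]$-modules $\cM(S)$, for $\Spec S$ a sufficiently small affine
open, with a bijective $\sigma$-linear endomorphism $\varphi$. If $\cM$ is
$G$-equivariant, then $G_y$ acts linearly on the fibre $\cM_y$. Let
$\Sigma_g \subseteq Y^g$ be the locus where $g$ acts nontrivially on $\cM_y$.
\end{defn}

\begin{lemma} \label{L:constant}
The set $\Sigma_g$ is a union of connected components of $Y^g$.
\end{lemma}
\begin{proof}
Let $\Spec S$ be a small affine open in an irreducible component of $Y^g$. The
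$g$-invariants of $\cM(S)$ form a direct summand, compatibly with base change.
Since $W(S)[1/p]$ is a domain, this summand has constant rank.
\end{proof}

\begin{construction} \label{C:evaluate}
A convergent log-$F$-isocrystal on a smooth pair $(Y_0,D)$ gives an isocrystal on
$Y_0^{\perf}$, by evaluation on Witt vectors with the Teichm\"uller log structure.
Explicitly, let $\Spec R \subseteq Y_0$ have \'etale coordinates $\overline{t}_i$,
some of which cut out $D$. Lift these to coordinates $t_i$ on a formal lift
$\widetilde{R}$. Then extend scalars along the map
$\widetilde{R} \to W(R^{\perf})$ with $t_i \mapsto [\overline{t}_i]$. Two choices
define a map into the tube of the diagonal in the logarithmic product of the two
lifts. The logarithmic Taylor isomorphism therefore identifies the two results.
For the same reason, the construction commutes with pullback along morphisms of
smooth pairs and with extension of $k$.
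\end{construction}

\begin{lemma} \label{L:curve}
Let $C' \to C$ be a Galois cover of smooth curves over an algebraically closed
field. Let $c' \in C'$ lie over $c$, with inertia group $I$. Let $\cF$ be an
$F$-isocrystal on $C \setminus \{c\}$, overconvergent along $c$, whose pullback is
unipotent at $c'$. Apply Construction~\ref{C:evaluate} to the logarithmic
extension near $c'$, and let $V_0$ be the fibre at $c'$. Then $\cF$ is unipotent
at $c$ if and only if $I$ acts trivially on $V_0$.
\end{lemma}
\begin{proof}
If $\cF$ is unipotent at $c$, the logarithmic extension is pulled back from $C$,
so $I$ acts trivially on $V_0$.

Conversely, let $V$ be the space of horizontal sections over the Robba ring at
$c'$. It is the kernel of the nilpotent operator on the local monodromy
representation, so it meets every isotypic component for $I$. It thus suffices to
embed $V$ equivariantly into $V_0$. On the residue disc of $c'$, with coordinate
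$u$, the logarithmic extension has the form $(V_0 \otimes \cO, d + N\,du/u)$ with
$N$ nilpotent \cite[\S 3.6]{K1}. Elements of $V$ therefore extend over the disc,
and evaluation at $u=0$ identifies $V$ with $\ker N$.

To check equivariance, lift $g \in I$ to an automorphism $\tilde{g}$ of a formal
lift of a neighborhood of $c'$, preserving the divisor $u=0$. Taylor isomorphisms
respect horizontal sections, so $\tilde{g}$ induces the Galois action of $g$ on
$V$. Its action on $V_0$ differs from the one given by
Construction~\ref{C:evaluate} by a logarithmic Taylor isomorphism. The latter is
$\exp(aN)$ for a scalar $a$, which is the identity on $\ker N$.
\end{proof}

\begin{construction} \label{C:Y}
By Chow's lemma, assume that $X$ is quasi-projective. By Kedlaya's theorem, $F$
has a finite Galois stabilizing extension. Apply de Jong's theorem on Galois
alterations \cite[Theorem~5.13]{dJ} to the normalization of $X$ in this
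extension. We obtain a smooth pair $(Y_0,D)$, a projective alteration
$Y_0 \to X$, and a finite group $G$ acting faithfully on $(Y_0,D)$ over $X$. Here
$D$ contains the preimage of $Z$, the field $k(Y_0)$ is stabilizing, and
$k(Y_0)^G$ is purely inseparable over $F$.

The logarithmic extension of $\cE$ to $(Y_0,D)$ is unique, hence $G$-equivariant.
It gives an equivariant isocrystal $\cM$ of rank $r$ on the $G$-variety
$Y = Y_0^{\perf}$. Let $L \subset F^{\alg}$ be the function field of $Y$, so that
the absolute Galois group $\Gamma_F$ surjects onto $G$.

An \emph{active pair} $(w,\gamma)$ consists of a valuation $w$ of $F^{\alg}$
centered on $Y$, and an element $\gamma \in I_w \subseteq \Gamma_F$ acting
nontrivially on the fibre of $\cM$ at $\Spec \kappa_w \to Y$. This notion is
unchanged by modifications of $Y$.
\end{construction}

\begin{prop} \label{P:criterion}
Let $F'/F$ be finite and separable. If there is no active pair $(w,\gamma)$ with
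$\gamma \in \Gamma_{F'}$, then $F'$ is stabilizing.
\end{prop}
\begin{proof}
Take a test curve with $F' \subseteq \kappa(C)$. After a purely inseparable cover,
we may assume that $k(Y_0)^G \subseteq \kappa(C)$. Embed $F^{\alg}$ into
$\kappa(C)^{\alg}$ over $F'$, and let $C'$ be the normalization of $C$ in
$\kappa(C)k(Y_0)$. It is Galois over $C$ with group contained in $G$, and by
properness it maps equivariantly to $Y_0$.

Choose $c' \in C'$ over $c$, and extend its valuation to $\kappa(C)^{\alg}$. Each
$g$ in the inertia group of $c'$ lifts to an inertia element of this extension.
Restricting to $F^{\alg}$ gives a pair $(w,\gamma)$ with
$\gamma \in I_w \cap \Gamma_{F'}$ mapping to $g$. This pair is not active, so $g$
acts trivially on the fibre at $c'$. Now apply Lemma~\ref{L:curve}.
\end{proof}

\section{Approximation at ramified valuations}
\label{sec:approx}

In this section, we show that an invariant section given on a closed subset can
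be approximated by one invariant rational section, at all valuations whose
ramification is confined to that subset.

\setcounter{theorem}{0}
\begin{hypothesis}
Throughout this section, $Y$ is an arbitrary $G$-variety with function field $L$
and quotient $\overline{Y} = Y/G$. Let $B \subseteq Y$ be a $G$-stable closed
subset.
\end{hypothesis}

\subsection{Split hypersurfaces}

Say that $x \in \overline{Y}$ \emph{splits} if the points of $Y$ above it have
residue field $\kappa(x)$. Recall that all residue fields here are perfect.

\begin{lemma} \label{L:split}
Let $A$ be an ample line bundle on $\overline{Y}$. Some positive power of $A$ has
a nonzero section such that every point of its zero locus splits.
\end{lemma}
\begin{proof}
Put $d = \dim Y$. We first construct a finite cover $Y^* \to \overline{Y}$, with
$Y^*$ integral, such that $x$ splits whenever it has a preimage in $Y^*$ of degree
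at most $d$. (Finiteness is understood up to perfection.)

Let $\eta \in \overline{Y}$ be any point, and let $\kappa_1$ be the residue field
of a point of $Y$ above it. This is Galois over $\kappa(\eta)$. By Artin--Schreier,
the absolute Galois group of $\kappa(\eta)$ is torsion-free. By compactness, there
is therefore a finite Galois extension $\kappa_2 \supseteq \kappa_1$ of
$\kappa(\eta)$ such that every element of $\Gal(\kappa_2/\kappa(\eta))$ of order at
most $d$ fixes $\kappa_1$. Lift the minimal polynomial of a primitive element of
$\kappa_2$ to a monic polynomial over $\cO_{\overline{Y},\eta}$. Let $Y^*_\eta$ be
the normalization of $\overline{Y}$ in its splitting field. Every residue field of
$Y^*_\eta$ above $\eta$ contains $\kappa_2$.

Over a dense open subset $S$ of the closure of $\eta$, these data spread out to
finite \'etale Galois covers $S_2 \to S_1 \to S$, and to $S$-morphisms
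$Y^*_\eta|_S \to S_2$ and $S_1 \to Y|_S$. Suppose that $x \in S$ has a preimage of
degree at most $d$ in $Y^*_\eta$. Its decomposition group in $\Gal(S_2/S)$ has
order at most $d$, so it acts trivially on $S_1$. Hence $x$ splits. By noetherian
induction, finitely many such sets $S$ cover $\overline{Y}$. Take $Y^*$ to dominate
the corresponding $Y^*_\eta$.

Now suppose that $k$ is infinite, and work on models of finite type. For $\nu$
large, some finite-dimensional space of sections of $A^\nu$ on $Y^*$ takes
independent values at any $d+1$ distinct geometric points. The $(d+1)$-tuples of
distinct points lying in a common fibre of $Y^* \to \overline{Y}$ form a variety
of dimension at most $d$. Each tuple imposes $d+1$ linear conditions. A general
section therefore vanishes at no more than $d$ points of any geometric fibre. Every
point in the zero locus of its norm to $\overline{Y}$ has a preimage of degree at
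most $d$, and so splits.

If $k$ is finite, we may assume that $\overline{Y}$ is geometrically integral.
Choose a prime $\ell \nmid \#G$. The argument above did not use the connectedness of
$Y$, so it applies over the $\ZZ_\ell$-extension of $k$. Descend the section to a
finite level and take its norm to $\overline{Y}$. Above its zero locus, the residue
degrees of $Y \to \overline{Y}$ are powers of $\ell$ dividing $\#G$, so they equal
$1$.
\end{proof}

\subsection{Partitions of unity}

\begin{defn}
A valuation $w$ of $L$ centered on $Y$ is \emph{trapped by $B$} if, for some
$g \in I_w$, the connected component of $Y^g$ containing the center of $w$ lies in
$B$. The trapped valuations form a closed subset of the Riemann--Zariski space of
$Y$, for the Zariski topology. Indeed, $g \notin I_w$ means that $ga - a$ is nonzero
with inverse in $\cO_w$ for some $a \in \cO_w$, which is an open condition. In
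particular, the set of trapped valuations is quasi-compact.

For a rational section $t$ of a vector bundle, write $w(t)$ for the least
valuation of its coordinates in a basis at the center of $w$. For a finitely
generated ideal sheaf $\cI$, define $w(\cI)$ similarly, using local generators.
\end{defn}

\begin{lemma} \label{L:partition}
Suppose that $B \neq Y$, and let $\cI$ be a $G$-stable finitely generated ideal
sheaf with zero locus $B$. Let $s_0,\dots,s_n$ be nonzero sections of an ample line
bundle $A$ on $\overline{Y}$, with no common zero. For each positive integer $R$,
there exist $\lambda_0,\dots,\lambda_n \in L^G$ with sum $1$ such that
\[
w(\lambda_\alpha) \geq R\,w(s_\alpha) - w(\cI)
\]
for all $\alpha$ and all $w$ trapped by $B$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{L:split} to the perfection of $Y \times \PP^n$, with $G$ acting
on the first factor. We obtain a form $Q(x_0,\dots,x_n)$ of positive degree, with
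coefficients in a power of $A$, every point of whose zero locus splits. We claim
that there is an integer $c$ such that
\begin{equation} \label{eq:loj}
w(Q) \leq c\,w(\cI)
\end{equation}
for all valuations $w$ on $Y \times \PP^n$ trapped by $B \times \PP^n$.

These conditions are open and grow weaker as $c$ increases. By quasi-compactness,
it suffices to treat a single $w$. Let $g \in I_w$ be an element which exhibits
$w$ as trapped, and put
\[
\mathfrak{p} = \{a \in \cO_w : w(a) > c\,w(\cI) \text{ for all } c\}.
\]
This is a $g$-stable prime ideal. It defines a generization $\xi$ of the center of
$w$, lying outside $B \times \PP^n$ and carried to itself by $g$. If
\eqref{eq:loj} fails for all $c$, then $Q$ vanishes at $\xi$. The image of $\xi$
then splits, so $g$ acts trivially on $\kappa(\xi)$. Thus $\xi$ lies in
$(Y \times \PP^n)^g$, in the same connected component as the center of $w$. That
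component lies in $B \times \PP^n$, a contradiction. This proves the claim.

Now let $w$ be a valuation of $L$ trapped by $B$, and take $x \in \PP^n(L^G)$.
Invariant local coordinates at $x$ define a $G$-stable lexicographic valuation on
the function field of $\PP^n_L$, with residue field $L$. Its composite with $w$ is
trapped by $B \times \PP^n$. Applying \eqref{eq:loj} to the composite gives
\begin{equation} \label{eq:aniso}
Q(x) \neq 0, \qquad w(Q(x)) \leq c\,w(\cI) \quad \text{if } \min_\alpha w(x_\alpha) = 0.
\end{equation}

We may assume that a trapped valuation exists. Write
$Q = \sum_\alpha x_\alpha Q_\alpha$, with the $Q_\alpha$ forms of degree one less.
Choose $p^j \geq c$, put $x = (s_0^{Rp^j} : \cdots : s_n^{Rp^j})$, and set
\[
\lambda_\alpha = \bigl( x_\alpha Q_\alpha(x) / Q(x) \bigr)^{1/p^j}.
\]
These elements lie in the perfect field $L^G$ and have sum $1$. By
\eqref{eq:aniso}, we have
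$w(\lambda_\alpha) \geq R\,w(s_\alpha) - cp^{-j} w(\cI)$, as required.
\end{proof}

\subsection{Extension of invariant sections}

Since $p$ may divide $\#G$, we cannot produce invariant sections by averaging.
We use instead weighted averages whose weights have very small poles, as in the
proof of almost purity in characteristic $p$.

\begin{lemma} \label{L:local}
Let $U \subseteq Y$ be a $G$-stable affine open. Let $T \to U$ be an equivariant
torsor under an equivariant vector bundle $\cV$. Suppose that $G_y$ acts trivially
on $T_y$ for every geometric point $y$ of $U \setminus B$. Then every invariant
section of $T$ over $U \cap B$ extends to an invariant section over $U$.
\end{lemma}
\begin{proof}
Filter $U$ by the closed sets $(U \cap B) \cup \{y: \#G_y \geq i\}$. Each is cut
out by finitely many invariant functions, which we impose one at a time. It then
suffices to treat the following step. We have a $G$-stable closed subscheme
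$\Spec S \subseteq U$ and $f \in S^G$, such that $\Spec S[1/f]$ misses $B$ and has
stabilizers of constant order. We must extend an invariant section from the zero
locus of $f$ to $\Spec S$.

Choose any extension $t$. The ideal of the zero locus is $J = (f^{1/p^\infty})$.
Hence there is $\epsilon > 0$ such that $gt - t \in f^\epsilon \cV$ for all $g$.

On $\Spec S[1/f]$, the subgroup $G_y$ is locally constant. Where it equals $H$, the
group $N_G(H)/H$ acts freely. So the quotient map is finite \'etale, and by the
surjectivity of the trace there is $\theta \in S[1/f]$ whose sum over each geometric
orbit is $1$. Order the elements of $G$. Let $e_g \in S[1/f]$ be the idempotent equal
to $1$ at those $y$ for which $g$ is the first element of $G_y g$. Put
$\theta_g = e_g \cdot g\theta$.

Since $S$ is reduced, $J$ injects into $S[1/f]$. For $j$ large, each
$f^\epsilon \theta_g^{1/p^j}$ belongs to $J$. Consequently
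\[
t' = t + \sum_{g \in G} \theta_g^{1/p^j} (gt - t)
\]
is a section over $\Spec S$ which agrees with $t$ modulo $J$.

Let $y$ be a geometric point with $f(y) \neq 0$. For $y'$ in its orbit, all elements
of $G$ taking $y'$ to $y$ induce the same map $\tau_{y'}: T_{y'} \to T_y$. Then
$t'(y)$ is the affine combination
$\sum_{y' \in Gy} \theta(y')^{1/p^j} \tau_{y'}(t(y'))$, which is equivariant in $y$.
So $t'$ is invariant at every geometric point, and hence invariant.
\end{proof}

\begin{defn}
An \emph{affine tower} over $Y$ is a sequence of perfect $G$-schemes
$\cA = \cA_l \to \cdots \to \cA_0 = Y$, in which each map is an equivariant torsor
under an equivariant vector bundle.
\end{defn}

\begin{theorem} \label{T:approx}
Let $\cA$ be an affine tower over $Y$, such that $G_y$ acts trivially on $\cA_y$
for every geometric point $y$ of $Y \setminus B$. Let $a: B \to \cA$ be an
invariant section. Then there is an invariant section $\tilde{a}: \Spec L \to \cA$
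with the following property. For every $w$ trapped by $B$, the section $\tilde{a}$
extends over $\Spec \cO_w$, and agrees with $a$ on $\Spec \kappa_w$.
\end{theorem}
\begin{proof}
If $B = Y$, restrict $a$ to the generic point. Otherwise we induct on $l$, the
case $l=0$ being trivial. Let $a_1$ be the image of $a$ in $\cA_1$, which is a
torsor under a vector bundle $\cV$.

Choose nonzero sections $s_\alpha$ of an ample line bundle on $\overline{Y}$ whose
nonvanishing loci $U_\alpha \subseteq Y$ are affine and cover $Y$. By
Lemma~\ref{L:local}, $a_1$ extends to an invariant section $t_\alpha$ over each
$U_\alpha$. For $R$ large, each $(s_\alpha/s_\beta)^R (t_\alpha - t_\beta)$ extends
to a section of $\cV$ over $U_\beta$ vanishing on $B$. Choose a $G$-stable finitely
generated ideal $\cI$ with zero locus $B$. After replacing its generators by
$p$-power roots, we may assume that all these sections lie in $\cI^2 \cV$.

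Take $\lambda_\alpha$ as in Lemma~\ref{L:partition}, and form the invariant rational
section $t = \sum_\alpha \lambda_\alpha t_\alpha$ of $\cA_1$. If $w$ is trapped and
centered on $U_\beta$, then
\begin{equation} \label{eq:close}
w(t - t_\beta) \geq \min_\alpha \{ w(\lambda_\alpha) - R\,w(s_\alpha) + 2w(\cI) \}
\geq w(\cI).
\end{equation}

Let $\cJ_\beta$ be the fractional ideal on $U_\beta$ generated by the coordinates of
$t - t_\beta$. Choose a modification of $Y$ on which $\cI$ and the nonzero
$\cJ_\beta$ become invertible. Inside it, let $Y'$ be the union over $\beta$ of the
open sets above $U_\beta$ on which $\cJ_\beta \subseteq \cI$. This is a $G$-variety.
Let $B' \subseteq Y'$ be the preimage of $B$. Then $t$ is a morphism $Y' \to \cA_1$,
equal to $a_1$ on $B'$.

By \eqref{eq:close}, every valuation trapped by $B$ is centered on $Y'$. It is also
trapped by $B'$, because connected components of $(Y')^g$ map into connected
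components of $Y^g$. We conclude by applying the induction hypothesis to the tower
$\cA \times_{\cA_1} Y'$ over $Y'$, with the section over $B'$ induced by $a$.
\end{proof}

\section{Lattices and strata}
\label{sec:lattices}

In this section, we divide $Y$ into at most $m$ strata carrying level structures.
We then express each level structure as a section of an affine tower which is
defined over all of $Y$.

\setcounter{theorem}{0}
\begin{hypothesis}
For the rest of the paper, let $Y, G, L, \cM$ be as in Construction~\ref{C:Y}.
\end{hypothesis}

\subsection{Lattices in families}

A \emph{lattice} in an isocrystal is a compatible system of finite projective
$W(S)$-submodules which generate it. We use two results of Bhatt and Scholze,
the first of which builds on work of Zhu \cite{Zhu}. The lattices in $W(S)[1/p]^n$
lying between $p^aW(S)^n$ and $p^{-a}W(S)^n$ are represented by the perfection of a
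projective scheme \cite[Theorem~1.1]{BS}. Moreover, a universal homeomorphism of
perfect schemes is an isomorphism \cite[Lemma~3.8]{BS}. In particular, a perfectly
proper morphism whose geometric fibres are single points is an isomorphism.

\begin{defn}
A \emph{chain} in $\cM$ is an increasing sequence of lattices $(M_i)_{i \in \ZZ}$
such that $M_{i+r} = p^{-1}M_i$ and each $M_{i+1}/M_i$ is a line bundle.
\end{defn}

\begin{lemma} \label{L:chain}
After a modification of $Y$, there is a $G$-stable chain $M_\bullet$ in $\cM$ with
$\varphi M_0 \subseteq M_0$.
\end{lemma}
\begin{proof}
First work at the generic point $\eta$. The slopes are nonnegative, so the sum of
the images of a lattice under all $g\varphi^i$, for $g \in G$ and $i \geq 0$, is a
lattice $M_{0,\eta}$. By Galois descent, the $L$-vector space
$p^{-1}M_{0,\eta}/M_{0,\eta}$ has a $G$-stable complete flag. This gives a chain
$M_{\bullet,\eta}$.

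Over a small affine open $\Spec S$, write $\cM(S) \oplus \cM' = W(S)[1/p]^n$, and
choose a lattice $M'_\eta$ in the generic fibre of $\cM'$. By projectivity, the
lattices $M_{i,\eta} \oplus M'_\eta$ extend over a blowup of $\Spec S$. Choose a
modification dominating these blowups, for a finite cover of $Y$.

For an affine open $\Spec S_1$ of the modification lying over $\Spec S$, we have
$W(S_1) = W(S_1)[1/p] \cap W(L)$. The extended lattice is therefore the intersection
of $W(S_1)[1/p]^n$ with $M_{i,\eta} \oplus M'_\eta$. It has
\[
M_i(S_1) = \cM(S_1) \cap M_{i,\eta}
\]
as a direct summand. So these intersections are lattices. From their definition,
they glue, and they inherit the inclusions and the $G$-stability. The determinant
of $M_i \to M_{i+1}$ is locally a unit of $W(S_1)[1/p]$, hence a power of $p$ times a
unit of $W(S_1)$. The exponent is $1$, as one sees at $\eta$. Thus $M_{i+1}/M_i$ is a
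line bundle.
\end{proof}

We make this modification and fix $M_\bullet$. By Grothendieck's specialization
theorem \cite[Theorem~2.3.1]{Katz}, the Newton polygon of $\cM$ rises under
specialization, with fixed endpoints. So all slopes at all points lie in $[0,r]$.

\begin{lemma} \label{L:sum}
Let $\Lambda_1,\dots,\Lambda_s$ be lattices in an isocrystal on a locally closed
subscheme of $Y$. The length of $(\sum_i \Lambda_{i,y})/\Lambda_{1,y}$ is lower
semicontinuous in $y$. On each level set of this function, there is a unique
lattice with fibres $\sum_i \Lambda_{i,y}$.
\end{lemma}
\begin{proof}
Consider the lattices which contain every $\Lambda_i$ and have length $j$ over
$\Lambda_1$. They form a perfectly proper scheme over the base. Its image is the
set where the length in question is at most $j$. Over the set where the length
equals $j$, its geometric fibres are single points.
\end{proof}

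\subsection{A stratification of bounded length}

The next construction follows Zink's construction of slope divisible lattices
\cite{Zink}; what we add is the count. At a geometric point, the \emph{relative
position} of a lattice $N$ is its orbit under the stabilizer of $M_\bullet$. In a
basis $e_1,\dots,e_r$ of $M_0$ adapted to the chain, each orbit contains a unique
lattice $\bigoplus_i p^{-a_i}We_i$. The orbit is determined by the lengths of the
modules $(N+M_i)/M_i$.

\begin{prop} \label{P:strata}
There are $G$-stable closed subsets
$Y = B_0 \supseteq B_1 \supseteq \cdots \supseteq B_m = \emptyset$ such that each
$B_i \setminus B_{i+1}$ carries the following data:
\begin{enumerate}
\item[(a)] a $G$-stable lattice $N$ in $\cM$, of constant relative position;
\item[(b)] a $G$-equivariant $\sigma^h$-linear bijection $\Phi: N \to N$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that a semicontinuous function takes at most $c$ values in a partially
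ordered set. Then its level sets are the successive differences of a filtration by
closed subsets, of length at most $c$. We refine repeatedly in this way, using
$G$-invariant functions, and multiply the resulting lengths.

Begin with the Newton polygon. Its slopes lie in $h^{-1}\ZZ \cap [0,r]$, so it
takes at most $(2hr)^r$ values. On one level set, let $\mu_1 < \cdots < \mu_s$ be
the slopes of $\varphi^h$. They are integers in $[0,hr]$. Put $\mu_0 = 0$ and
$\Lambda_0 = M_0$.

Suppose that we have a summand of $\cM$ with slopes $\mu_j,\dots,\mu_s$, and a
lattice $\Lambda_{j-1}$ in it with
$\varphi^h \Lambda_{j-1} \subseteq p^{\mu_{j-1}} \Lambda_{j-1}$. Put
$\psi_j = p^{-\mu_j}\varphi^h$, and at each geometric point form
\[
\Lambda'_j = \sum_{i=0}^{r-1} \psi_j^i \Lambda_{j-1}
\subseteq p^{-(r-1)(\mu_j - \mu_{j-1})} \Lambda_{j-1}.
\]
This is stable under $\psi_j$. Indeed, the minimal monic twisted polynomial in
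$\psi_j$ killing a given vector has degree at most $r$. Its coefficients are
integral, because the slopes of $\psi_j$ are nonnegative.

The length of $\Lambda'_j/\Lambda_{j-1}$ takes at most $hr^3$ values. After refining
by this length, Lemma~\ref{L:sum} makes $\Lambda'_j$ a lattice on the stratum. The
multiplicity of the slope $0$ for $\psi_j$ is constant, and the base is perfect. So
there is a unique $\psi_j$-stable decomposition $\Lambda'_j = N_j \oplus \Lambda_j$,
with $\psi_j$ bijective on $N_j$ and topologically nilpotent on $\Lambda_j$
\cite[\S\S 2.4, 2.5]{Katz}. Since $\varphi^h\Lambda_j \subseteq p^{\mu_j}\Lambda_j$,
we may continue.

After $s \leq r$ steps, put $N = \bigoplus_j N_j$ and
$\Phi = \bigoplus_j \psi_j|_{N_j}$. These are canonical, hence equivariant. We have
$M_0 \subseteq N \subseteq p^{-(r-1)hr}M_0$, so the relative position of $N$ takes at
most $(hr^2)^r$ values. By Lemma~\ref{L:sum}, we may refine by it. The total length
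is at most $(2hr)^r(hr^3)^r(hr^2)^r = m$.
\end{proof}

\subsection{Level structures as sections}

\begin{prop} \label{P:tower}
For each $i$, there is an affine tower $\cA \to Y$ with the following properties.
\begin{enumerate}
\item[(a)] The pullback of $\cM$ to $\cA$ has a $G$-stable lattice $N$, with an
equivariant $\sigma^h$-linear endomorphism $\Phi$ of $N/p^2N$.
\item[(b)] There is an invariant section $B_i \setminus B_{i+1} \to \cA$ along which
$\Phi$ is bijective.
\item[(c)] An element of $G_y$ which acts trivially on $\cM_y$ also acts trivially
on $\cA_y$.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume that the stratum is nonempty. Represent the relative position on it
by a coset representative of minimal length in the extended affine Weyl group, and
choose a reduced expression. This gives classes $c_1,\dots,c_l \in \ZZ/r\ZZ$ and an
integer $\tau$; we have $l=0$ if $r=1$. Consider sequences of chains
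$M_\bullet = M^0_\bullet, \dots, M^l_\bullet$ in which $M^j_b = M^{j-1}_b$ for all
$b \not\equiv c_j \pmod r$. They are parametrized by an iterated $\PP^1$-bundle over
$Y$, the Demazure resolution.

By the Bruhat decomposition, at a geometric point, each lattice in the given
relative position equals $M^l_\tau$ for exactly one such sequence. Moreover,
consecutive chains in that sequence are distinct. Over the stratum, impose the
closed condition that $M^l_\tau$ equal the lattice of Proposition~\ref{P:strata}.
The resulting scheme is perfectly proper with one-point geometric fibres. It is
therefore a section, invariant by uniqueness.

This section lies in the open subscheme $\cA'$ where consecutive chains are
everywhere distinct. At the $j$-th step of $\cA'$, with $b \equiv c_j$, one chooses a
complement to the line bundle $M^{j-1}_b/M^{j-1}_{b-1}$ in the rank $2$ bundle
$M^{j-1}_{b+1}/M^{j-1}_{b-1}$. Such complements form a torsor under a line bundle.
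Hence $\cA'$ is an affine tower.

Put $N = M^l_\tau$ on $\cA'$. Let $\cA \to \cA'$ parametrize the $\sigma^h$-linear
endomorphisms $\Phi$ of $N/p^2N$. The reduction of $\Phi$ modulo $p$ is a point of a
vector bundle, and its lifts form a torsor under a vector bundle. So $\cA$ is an
affine tower. Proposition~\ref{P:strata}(b) gives the section in (b). Property (c)
holds because the points of $\cA_y$ are lattices in $\cM_y$ together with maps
between their quotients.
\end{proof}

\section{Induction on the strata}
\label{sec:induct}

In this section, we remove the active pairs one stratum at a time. We identify
finite separable extensions of $F$ with finite extensions of its perfect closure
$L^G$.

\subsection{One stratum}

\begin{prop} \label{P:step}
Let $F_i/F$ be a finite separable extension. Suppose that every active pair
$(w,\gamma)$ with $\gamma \in \Gamma_{F_i}$ is centered on $B_i$. Then there is a
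continuous homomorphism $\rho: \Gamma_{F_i} \to H_r$ such that every active pair with
$\gamma \in \ker\rho$ is centered on $B_{i+1}$.
\end{prop}
\begin{proof}
Call an active pair \emph{relevant} if $\gamma \in \Gamma_{F_i}$ and $w$ is centered
outside $B_{i+1}$. We may assume that a relevant pair exists. We need
$\rho(\gamma) \neq 1$ for every relevant pair.

Replace $L$ by $LF_i$, the group $G$ by the image of $\Gamma_{F_i}$, and $Y$ by the
normalization of $Y \setminus B_{i+1}$ in $LF_i$. Let $B$ be the preimage of $B_i$.
Pull back $\cM$, the tower $\cA$ of Proposition~\ref{P:tower}, and its section, which
we now write as $a: B \to \cA$.

We first arrange that $\Sigma_g \subseteq B$ for all $g \in G$. As $Y'$ runs over the
modifications of $Y$, consider the sets of points of $\Sigma_g(Y')$ not lying over
$B$. They form a cofiltered system of compact Hausdorff spaces, for the
constructible topology. A point of the limit is a valuation of $L$ centered outside
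$B$, whose inertia group contains $g$, and at whose center $g$ acts nontrivially on
$\cM$. Inertia elements lift to $F^{\alg}$. Such a point would therefore give an
active pair contradicting the hypothesis. So the limit is empty, and hence so is one
of the terms. We replace $Y$ by a modification which works for every $g$.

By Proposition~\ref{P:tower}(c), the hypothesis of Theorem~\ref{T:approx} now holds.
Let $\tilde{a}$ be the section which that theorem provides. By
Lemma~\ref{L:constant}, for each relevant pair $(w,\gamma)$, the restriction of $w$
to $L$ is trapped by $B$. Thus $\tilde{a}$ extends over $\cO_w$ and reduces to $a$.
In particular, $\tilde{a}^*\Phi$ is bijective over $\kappa_w$. It is then bijective
over $\cO_w$, and so also over $L$.

Since $\tilde{a}$ is invariant, $\Gamma_{F_i}$ acts continuously on
\[
V = \bigl( \tilde{a}^*N \otimes_{W(L)} W_2(F^{\alg}) \bigr)^{\Phi = 1}.
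\]
By Lang's theorem, $V$ is free of rank $r$ over $W_2(\FF_{p^h})$. Let $\rho$ be this
representation.

Let $(w,\gamma)$ be relevant. The ring $\cO_w$ is strictly henselian and $\Phi$ is
bijective over it. So the bases fixed by $\Phi$ form a split finite \'etale
$\cO_w$-scheme. It follows that $V$ lies in the $W_2(\cO_w)$-module
$\tilde{a}^*N/p^2$ and generates it. Let $N_w$ be the fibre of $\tilde{a}^*N$ over
$\kappa_w$, a lattice in the corresponding fibre of $\cM$. Reduction gives a
$\gamma$-equivariant map $V \to N_w/p^2N_w$ whose image generates the target.

Suppose that $\rho(\gamma) = 1$. Then $\gamma$ acts trivially on $N_w/p^2N_w$. It acts
on $N_w$ linearly and with finite order, and the group
$1 + p^2M_r(W(\kappa_w))$ is torsion-free. So $\gamma$ acts trivially on $N_w$. This
contradicts the activity of the pair.
\end{proof}

\subsection{Completion of the proof}
\label{subsec:completion}

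\begin{proof}[Proof of Theorem~\ref{T:main}]
Make the reductions of Lemma~\ref{L:reduce}, and choose the $B_i$ as in
Proposition~\ref{P:strata}. The hypothesis of Proposition~\ref{P:step} holds for
$F_0 = F$, because $B_0 = Y$. Given $F_i$, let $F_{i+1}$ be the separable extension
cut out by $\rho$. Since $B_m$ is empty, no active pair has
$\gamma \in \Gamma_{F_m}$. By Proposition~\ref{P:criterion}, the field $F_m$ is
stabilizing. Lemma~\ref{L:test} finishes the proof.
\end{proof}

\section{The prime-to-$p$ part of the degree}
\label{sec:sharp}

In this section, we prove Theorem~\ref{T:sharp}. For the upper bound, we treat one
prime at a time, and then merge the resulting covers.

\subsection{A lower bound}

\begin{prop} \label{P:lower}
Let $\Delta$ be a finite subgroup of $\GL_r(\QQ_p)$. Over any perfect $k$, there
exist $X, Z, \cE$ as in Hypothesis~\ref{H:main}, with $X$ projective, such that
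$\#\Delta$ divides the degree of every alteration on which $\cE$ is semistable.
\end{prop}
\begin{proof}
Let $P$ be the projective closure of a nonzero faithful linear representation of
$\Delta$ over $k$. Put $X = P/\Delta$, and let $X \setminus Z$ be the image of the free
locus. Let $\cE$ be the unit-root isocrystal defined by $\Delta \to \GL_r(\QQ_p)$.

Suppose that $\cE$ is semistable on an alteration $X_1$ of degree $\delta$. The
$\Delta$-torsor is then unramified along the boundary of $X_1$. By purity, it extends
to a $\Delta$-torsor $T \to X_1$. There is a proper equivariant map $\pi: T \to P$ of
generic degree $\delta$, so the perfect complex $R\pi_*\cO_T$ has rank $\delta$. Taking
its derived fibre at the origin gives
\[
\delta = \sum_i (-1)^i \chi\bigl(\pi^{-1}(0), \mathrm{Tor}_i^{\cO_P}(\cO_T, k)\bigr).
\]
These sheaves are equivariant, and $\Delta$ acts freely on the proper scheme
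$\pi^{-1}(0)$. Euler characteristics are multiplicative in finite \'etale covers
\cite[Example~18.3.9]{Ful}. Hence each term is divisible by $\#\Delta$.
\end{proof}

For $\ell \neq p$, a Sylow $\ell$-subgroup of $\GL_r(\FF_p)$ lifts to $\GL_r(\ZZ_p)$,
and its order is the $\ell$-part of $\Pi_r$. This proves the last assertion of
Theorem~\ref{T:sharp}. It also shows that the bound in Theorem~\ref{T:main} must
depend on both $p$ and $r$.

\subsection{One prime at a time}

For $k$ finite and $X$ proper, we use the following facts about companions
\cite{Abe, AE, Kcomp}. Over $\overline{\QQ}_p$, each constituent of $\cE$ is the twist,
by a constant $c_j$, of an irreducible object $\cE_j$ with determinant of finite
order. The Frobenius polynomials of the $\cE_j$ have coefficients in $\cO_E[1/p]$
for a number field $E$. For each embedding $E \to \overline{\QQ}_\lambda$ with
$\lambda \neq p$, there are lisse sheaves $\cF_j$ on $X \setminus Z$ with the same
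Frobenius polynomials. Finally, on any smooth curve mapping to $X \setminus Z$, the
isocrystal $\cE_j$ is unipotent at all points at infinity if and only if $\cF_j$ is.

The choice of $\lambda$ below follows Minkowski's method, as presented in
\cite{Serre}.

\begin{lemma} \label{L:ell}
Suppose that $k$ is finite and $X$ is proper. For each prime $\ell \neq p$, there is a
finite Galois stabilizing extension $F^{(\ell)}$ of $F$ such that the $\ell$-part of
its degree divides $\Pi_r$.
\end{lemma}
\begin{proof}
The coefficients of the Frobenius polynomials of $\cE$ lie in $\QQ_p$, and also in the
finitely generated domain $R_1 = \cO_E[1/p][c_j^{\pm 1}]$. Let $R_0$ be a ring generated
by finitely many of them, whose fraction field contains them all. After inverting an
element of $R_0$, we may assume that $R_0$ is normal and that $R_1$ is faithfully flat
over it. All the coefficients then lie in $R_1 \cap \Frac R_0 = R_0$.

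The algebraic closure $E_0$ of $\QQ$ in $\Frac R_0$ is a number field contained in
$\QQ_p$. The Frobenius at the resulting place acts on $\ell^b$-th roots of unity by the
$p$-th power. By the Chebotarev theorem, for each $b$ there are infinitely many primes
of $E_0$ with prime norm $\lambda \equiv p \pmod{\ell^b}$. By Lang--Weil, all but finitely
many of these extend to maps $R_0 \to \FF_\lambda$. Take $b$ and $\lambda$ large, so that
$\lambda \nmid \#G$, and $\#\GL_r(\FF_\lambda)$ has the same $\ell$-part as $\Pi_r$.

Extend the chosen map to $R_1 \to \overline{\FF}_\lambda$. By flatness over $\ZZ$, lift it
to $R_1 \to \overline{\ZZ}_\lambda$. Let $\cF$ be the sum of the corresponding $\cF_j$,
twisted by the images of the $c_j$. Its semisimplified residual representation has
characteristic polynomials over $\FF_\lambda$. It is therefore conjugate into
$\GL_r(\FF_\lambda)$ \cite[Lemme~6.13]{DS}. Let $U' \to X \setminus Z$ be the \'etale
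cover which it cuts out, and let $F^{(\ell)}$ be the function field of $U'$.

On $U'$, the monodromy group of $\cF$ is pro-$\lambda$. Take a curve over a finite
extension of $k$, mapping to $U'$. By Grothendieck's local monodromy theorem, $\cF$
becomes unipotent at infinity on a Galois cover of this curve of $\lambda$-power degree.
So does $\cE$. Hence the local monodromy groups of $\cE$ along such a curve are
$\lambda$-groups.

Now take a test curve with $F^{(\ell)} \subseteq \kappa(C)$. Form $C' \to Y_0$ and $c'$ as
in the proof of Proposition~\ref{P:criterion}, and let $g$ lie in the inertia group of
$c'$. By Lemma~\ref{L:curve}, it suffices to show that $g$ acts trivially on the fibre
at $c'$. Consider the data of $C'$, $c'$, $g$, the map to $Y_0$, and the $g$-invariant
rational map to $U'$. Spread these out over a $k$-variety, and specialize at a general
closed point. By Lemma~\ref{L:constant}, this does not change whether $g$ acts trivially.

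After specialization, the local monodromy group of $\cE$ on $C'/\langle g \rangle$ at the
image of $c'$ is a $\lambda$-group. It is also a quotient of $\langle g \rangle$, so it is
trivial. By Lemma~\ref{L:curve} again, $g$ acts trivially on the fibre.
\end{proof}

\subsection{Merging covers}

The next argument uses complete intersections avoiding fixed loci, as in \cite{KV},
and the description of degrees of points over Hilbertian fields, as in \cite{GLL}.

\begin{lemma} \label{L:merge}
Suppose that $k$ is infinite. Let $E_1,\dots,E_s$ be finite separable stabilizing
extensions of $F$, and let $\delta$ be the greatest common divisor of their degrees.
Every sufficiently large multiple of $\delta$ is the degree of a separable stabilizing
extension.
\end{lemma}
\begin{proof}
Let $L'$ be a finite Galois extension of $F$ containing the $E_i$, with group $\Delta$.
Let $Y'$ be a projective model of $L'$ with an action of $\Delta$, and put
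$d = \dim Y'$. Form the $\Delta$-set $S = \bigsqcup_i \Hom_F(E_i,L')$. Let $P$ be the
projective space of lines in $k[S]^{\oplus(d+2)}$, and let $b$ be its dimension. View
$S$ as the set of coordinate points of the first summand.

Let $\Omega \subset P$ be the union of the fixed loci of those elements of $\Delta$ which
fix no point of $S$. Such elements are not scalar on $k[S]$, so $\Omega$ has codimension
at least $d+2$. Thus $\Omega \times Y'$ has dimension at most $b-2$. It is disjoint from
$S \times Y'$.

In $(P \times Y')/\Delta$, intersect $b-1$ general hypersurfaces of large degree which
contain the image of $S \times Y'$. The result $\cC$ misses the image of
$\Omega \times Y'$. By Hilbert's Theorem~90, the generic fibre of
$(P \times Y')/\Delta \to Y'/\Delta$ is $\PP^b_F$. The image of $S \times Y'$ meets it in
$\bigsqcup_i \Spec E_i$. By Bertini's theorem, the generic fibre $\cC_F$ is a smooth
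complete intersection curve through these points. In particular, it is geometrically
connected.

Every large multiple $\nu$ of $\delta$ is the degree of a very ample divisor on $\cC_F$,
hence of a separable map $\cC_F \to \PP^1_F$. Since $F$ is Hilbertian, $\cC_F$ has a
closed point whose residue field $F'$ is separable of degree $\nu$.

Take a test curve with $F' \subseteq \kappa(C)$. Let $I \subseteq \Delta$ be an inertia
group of $L'\kappa(C)/\kappa(C)$ above $c$. The local monodromy representation factors
through $I$, because $L'$ is stabilizing. Our point of $\cC_F$ lifts to an
$I$-equivariant $L'\kappa(C)$-point of the preimage of $\cC$ in $P \times Y'$. This
preimage is proper, so the point specializes to one fixed by $I$. It follows that each
$g \in I$ fixes a point of $S$. The fixed field of $g$ in $L'\kappa(C)$ then contains a
copy of some $E_i$. Since $E_i$ is stabilizing, $g$ acts trivially in the local
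monodromy representation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:sharp}]
Only the existence assertion remains. Let $k_\infty$ be the $\ZZ_p$-extension of $k$.
By Lemma~\ref{L:ell}, there are finitely many $\ell$ for which the greatest common
divisor of the degrees $[F^{(\ell)}k_\infty : Fk_\infty]$ divides $p^a\Pi_r$ for some $a$.
Enlarge $a$, and apply Lemma~\ref{L:merge} over $k_\infty$. We obtain a separable
stabilizing extension of $Fk_\infty$ of degree $p^a\Pi_r$.

This descends to an extension $F'$, of the same degree, of a finite level of
$Fk_\infty/F$. Test curves are defined over algebraically closed fields, so every
embedding $F' \to \kappa(C)$ extends to $F'k_\infty$. Hence $F'$ is stabilizing, and
$[F':F]$ is $\Pi_r$ times a power of $p$. We conclude by Temkin's theorem and
Lemma~\ref{L:test}, as in Corollary~\ref{C:main}.
\end{proof}

\end{document}
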